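\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\frA}{\mathfrak{A}}
\newcommand{\frm}{\mathfrak{m}}
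\newcommand{\rmM}{\mathrm{M}}
\newcommand{\Mloc}{\mathrm{M}^{\mathrm{loc}}}
\newcommand{\Mnv}{\mathrm{M}^{\mathrm{naive}}}
\newcommand{\Mreg}{\mathrm{M}^{\mathrm{reg}}}
\newcommand{\wti}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Semi-stable models over wildly ramified places]{Semi-stable models for unitary Shimura varieties over wildly ramified places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Shimura varieties for unitary similitude groups at a prime $p$ which ramifies in the imaginary quadratic field. The signature is arbitrary and $p=2$ is allowed. Suppose the group is quasi-split at $p$. If the parahoric level fixes a standard $\pi$-modular or self-dual lattice, as Iwahori level does, we construct a semi-stable model over the integers of the completed quadratic field. For the other parahoric levels we construct a regular log smooth model over the same ring. We deduce that unitary Shimura varieties over arbitrary CM fields have potentially semi-stable reduction at every prime of parahoric level, with no tameness hypothesis.
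\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
This paper concerns semi-stable integral models of unitary Shimura varieties at a prime $p$ which ramifies in the underlying imaginary quadratic field. Here \emph{semi-stable} means regular, with special fiber a reduced divisor with simple normal crossings. Zachos and Zhao \cite{ZZ1} found such models under four assumptions: $p$ is odd, the dimension $n$ is even, the level is the stabilizer of a $\pi$-modular lattice, and the signature is $(n-s,s)$ with $s\le 3$.

We remove all four assumptions, at the cost of a finite base extension for some levels. Our main concern is $p=2$. There the group is wildly ramified, and the local model has a second layer of singularities, whose depth is measured by the different.

\subsection{}
Let $K$ be an imaginary quadratic field and $(W,\phi)$ a hermitian $K$-space of dimension $n\ge 2$ and signature $(r,s)$. Let $G$ be its group of similitudes, and $(G,X)$ the usual Shimura datum, with reflex field $E\subset K$. Let $p$ be any prime ramified in $K$, and let $\pi$ be a uniformizer of $K_1=K\otimes\QQ_p$. Assume for the moment that $G_{\QQ_p}$ is quasi-split. This is automatic for odd $n$. For even $n$ it says that $\phi$ is split at $p$, as in \cite{ZZ1}.

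A point of the Bruhat--Tits building determines a periodic lattice chain $\Lambda_\bullet$ in $W\otimes\QQ_p$ and a smooth group scheme $\calG$, such that $P=\calG(\ZZ_p)$ is the stabilizer of $\Lambda_\bullet$. We call the chain \emph{modular} if it contains a $\pi$-modular or a self-dual lattice; see \S\ref{ss:parahoric} for the meaning of this when $p=2$. The level of \cite{ZZ1} and the Iwahori level are modular.

Put $\bK=K^pP$, with $K^p\subset G(\mathbb A_f^p)$ sufficiently small. Let $\calA^{\rm loc}_\bK$ be the normalization of the closure of $\Sh_\bK(G,X)\otimes_EK_1$ in the moduli scheme over $O_{K_1}$ of chains of abelian schemes (see \S\ref{s:Shimura}). A \emph{modification} is a projective morphism which is an isomorphism on generic fibers.

\subsection{}
Our main result is the following.

\begin{Theorem}\label{thm:main}
For every ramified prime $p$, every signature and every $\bK$ as above, there is a modification $\calA^{\rm reg}_\bK\to\calA^{\rm loc}_\bK$, flat over $O_{K_1}$, with a local model diagram
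\[
\begin{tikzcd}
&\wti\calA^{\rm reg}_\bK\arrow[dl,"\psi_1"']\arrow[dr,"\psi_2"]&\\
\calA^{\rm reg}_\bK&&\Mreg
\end{tikzcd}
\]
having these properties:
\begin{itemize}
\item[a)] $\psi_1$ is a $\calG$-torsor, and $\psi_2$ is smooth and $\calG$-equivariant.
\item[b)] If $\Lambda_\bullet$ is modular, then $\calA^{\rm reg}_\bK$ is semi-stable over $O_{K_1}$.
\item[c)] In all cases $\calA^{\rm reg}_\bK$ is regular and log smooth over $O_{K_1}$, and its reduced special fiber has simple normal crossings. There is an integer $e\ge1$, independent of $K^p$, such that $\calA^{\rm reg}_\bK\otimes O_L$ has a semi-stable modification for every finite extension $L/K_1$ of ramification index $e$.
\end{itemize}
\end{Theorem}

Log smoothness always refers to the log structures defined by the special fibers. The group $P$ can be slightly larger than the corresponding parahoric subgroup. Passing to the latter replaces the model by a finite \'etale cover (Remark \ref{rem:parahoric}).

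Theorem \ref{thm:main} comes from a statement about the local model $\Mloc$, defined in \S\ref{s:local}.

\begin{Theorem}\label{thm:local}
Let $F/F_0$ be any ramified quadratic extension of $p$-adic fields. For every $n$, every signature and every chain $\Lambda_\bullet$ as in \S\ref{ss:parahoric}, there is a $\calG$-equivariant modification $\Mreg\to\Mloc$ over $O_F$ which satisfies the analogues of b) and c). The semi-stable modification in c) is also equivariant.
\end{Theorem}

Once a finite extension is allowed, no hypothesis on the field or the hermitian space remains.

\begin{Theorem}\label{thm:CM}
Let $K$ be any CM field and $W$ any hermitian $K$-space. Let $G$ be its group of similitudes with rational multiplier. Let $p$ be any prime and $\bK=K^pK_p$, with $K_p$ parahoric and $K^p$ sufficiently small. For each place $v\mid p$ of the reflex field $E$, there is a finite extension $L/E_v$ such that the normalized PEL model of $\Sh_\bK(G,X)$ over $O_L$ has a semi-stable modification.
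\end{Theorem}

We recall earlier work, first for odd $p$. In signature $(n-1,1)$, semi-stable models are due to Pappas \cite{P} and Kr\"amer \cite{Kr} for a self-dual lattice, and to Zachos--Zhao \cite{ZZ2} and He--Luo--Shi \cite{HLS} for vertex lattices. Zachos \cite{Z} treated a self-dual lattice in signature $(n-2,2)$. Bijakowski--Zachos--Zhao \cite{BZZ} showed that the splitting models of \cite{ZZ1} are flat, normal and Cohen--Macaulay in all signatures. Recently Yang--Zachos--Zhao \cite{YZZ1,YZZ2} obtained potentially semi-stable models and regular models for many PEL data with maximal parahoric level. They exclude ramified unitary factors, which \cite{YZZ1} defers to later work. For $p=2$, Yang \cite{Y} studied the local models for odd $n$ and special parahoric level.

\smallskip
The proof has three steps. First, we put the local model in a $\Gm$-equivariant family over an annulus. We show that a space of broken $\Gm$-orbits modifies the fiber at one end into a toric scheme times the fiber at the other end, up to smooth equivalence (Theorem \ref{thm:broken}).

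Second, we apply this twice. The first family rescales $\pi$ to a unit. It replaces $O_F\otimes_{O_{F_0}}O_F$ by
\[
A'=O_F[u]/\big((u-1)(u-\bar\pi/\pi)\big)
\]
and the chain by a single lattice. For odd $p$ the algebra $A'$ is split and the new fiber is smooth. For $p=2$ it is not split. A second family, which rescales $u-1$, then separates its two branches.

Third, we remove the finite quotient singularities that have appeared. In the modular case this can be done without creating multiplicities.

Several ideas are borrowed. Blowing up Schubert strata in turn is the method of \cite{Ge,YZZ1}; compare \cite{MP} for conical stratifications. Our weighted blow-ups are written through Drinfeld's interpolation of a $\Gm$-action \cite{Dr}, or equivalently as cobordant blow-ups \cite{W}. Deforming the uniformizer to a variable goes back to \cite{PZ}, and to \cite{FHLR} and its references for wild groups. Hermitian quadratic forms are used at $p=2$ in \cite{An,Y}. Proposition \ref{prop:torify} adapts the torification of \cite{AdJ,AKMW}.

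Two things are left open. We do not determine the smallest $e$ for non-modular chains. Also, unlike \cite{ZZ1}, we give no description of our models as moduli of abelian schemes.

\smallskip
In \S\ref{s:prelim} and \S\ref{s:local} we set up lattice chains and local models over a general quadratic algebra. The three steps occupy \S\ref{s:broken}, \S\ref{s:two} and \S\ref{s:res}. Theorem \ref{thm:main} is proved in \S\ref{s:Shimura} and Theorem \ref{thm:CM} in \S\ref{s:CM}.

\section{Preliminaries}\label{s:prelim}

\subsection{Pairings and Lattice Chains}\label{ss:chains}
Let $R$ be a ring and $A=R[u]/(u^2-\theta u+\tau)$. Put $\bar u=\theta-u$ and $\ell(r_0+r_1u)=r_1$. The pairing $\ell(xy)$ on $A$ is perfect, and $\ell(\bar x)=-\ell(x)$.

A \emph{hermitian quadratic form} on an $A$-module is an $R$-quadratic form $q'$ with $q'(\xi x)=\xi\bar\xi q'(x)$ for $\xi\in A$. Its polar form $b'$ satisfies $b'(\xi x,y)=b'(x,\bar\xi y)$. Hence $b'=\ell\circ\beta'$ for a unique skew-hermitian form $\beta'$. On $A^n$ these forms are exactly
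\begin{equation}\label{eq:coeff}
q'(x)=\sum_iq_ix_i\bar x_i+\sum_{i<j}\ell(q_{ij}x_i\bar x_j),\qquad q_i\in R,\ q_{ij}\in A.
\end{equation}
Put $m=\lfloor n/2\rfloor$ and $j^*=n+1-j$. The standard form is
\[
q(x)=\sum_{j=1}^m\ell(x_j\bar x_{j^*})+x_{m+1}\bar x_{m+1},
\]
where the last term is present only for odd $n$. We write $b$ and $\beta$ for its associated forms.

Fix rational numbers $d_j\in[-1,0]$, with $d_j+d_{j^*}=-1$ for $j\ne j^*$ and $d_j=0$ for $j=j^*$. Suppose that $\tau$ is a non-zero-divisor which divides $\theta$. Then $uA=\bar uA$ and $u^2A=\tau A$. For $\rho\in\mathbb R$ put
\[
\Lambda_\rho=\bigoplus_ju^{\lceil\rho-d_j\rceil}Ae_j\subset A[1/\tau]^n .
\]
Let $\frA$ be the algebra of $A$-linear endomorphisms preserving every $\Lambda_\rho$. Let $\calQ$ be the module of hermitian quadratic forms on $A[1/\tau]^n$ such that
\begin{equation}\label{eq:integral}
q'(\Lambda_\rho)\subset\tau^{\lceil\rho\rceil}R,\qquad b'(\Lambda_\rho,\Lambda_\sigma)\subset\tau^{\lceil(\rho+\sigma)/2\rceil}R\qquad\text{for all }\rho,\sigma.
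\end{equation}
Dividing by these powers of $\tau$ gives $R$-valued forms $q'_\rho$ and $b'_{\rho\sigma}$. In coordinates, $\frA$ and $\calQ$ are given by
\[
g_{ij}\in u^{\lceil d_j-d_i\rceil}A\qquad\text{and}\qquad q_i\in\tau^{\lceil d_i\rceil}R,\quad q_{ij}\in u^{\lceil d_i+d_j\rceil+1}A .
\]
So both are free $R$-modules, and $q\in\calQ$. We regard them as affine spaces over $R$, and define
\[
\omega:\frA^\times\times\Gm\to\calQ,\quad(g,\nu)\mapsto\nu^{-1}q\circ g,\qquad\calG_R=\omega^{-1}(q).
\]
All these objects come by base change from the polynomial ring $\ZZ[\tau,\theta/\tau]$.

\subsection{Gradings}\label{ss:gradings}
We choose weights $w_j$ as follows. If no $d_j$ equals $-1/2$, let $w_j$ be the integer nearest to $d_j$. Otherwise let $w_j=d_j$ when $d_j\in\ZZ$, and $w_j=-1/2$ when $d_j\notin\ZZ$. In both cases
\begin{equation}\label{eq:weights}
\lceil d_j-d_i\rceil-1\le w_j-w_i\le\lceil d_j-d_i\rceil\qquad\text{for all }i,j.
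\end{equation}
We call the chain \emph{modular} if no $d_j$ equals $-1/2$, or if no $d_j$ is an integer. Put $N=1$ in the modular case and $N=2$ otherwise. Then $N(w_i-w_j)\in\ZZ$.

Suppose $R$ is graded with $\deg\theta=1$ and $\deg\tau=2$. Set $\deg u=1$ and $\deg e_j=w_j$. Since $\ell$ has degree $-1$, the form $q$ is compatible with the gradings. Let $E_{ij}$ be the elementary matrices. From (\ref{eq:weights}) we read off:

\begin{Lemma}\label{lem:grading}
a) $\frA$ has a homogeneous $R$-basis in degrees $\ge0$. It contains every $u^kE_{ij}$ of degree $>0$.

b) Each $\Lambda_\rho$ has a homogeneous $R$-basis whose degrees lie in a closed interval of length $2$.\qed
\end{Lemma}

\subsection{Norms}\label{ss:norms}
Let $R$ be a complete discrete valuation ring with uniformizer $\tau$. Then $A$ is a discrete valuation ring, and we normalize its valuation by $v(u)=1$. We have $v(\ell(\xi))\ge v(\xi)-1$, with equality when $v(\xi)$ is odd.

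Lattice chains $(\calL_\rho)$ in $V=A[1/\tau]^n$ with $\calL_{\rho+1}=u\calL_\rho$ correspond to additive norms $\alpha$, by $\calL_\rho=\{\alpha\ge\rho\}$. Write $\frA(\alpha)$ and $\calQ(\alpha)$ for the corresponding modules. Condition (\ref{eq:integral}) becomes
\[
v(q'(x))\ge2\alpha(x),\qquad v(b'(x,y))\ge\alpha(x)+\alpha(y).
\]
The second inequality is equivalent to $v(\beta'(x,y))\ge\alpha(x)+\alpha(y)+1$.

A norm has a splitting basis adapted to any given flag. Let $\vol(\alpha)$ be the value of the induced norm on $e_1\wedge\dots\wedge e_n$. Volumes are additive in exact sequences. We denote by $\alpha_0$ the norm of $\Lambda_\bullet$. For an endomorphism $\psi$ of $V$ put $q_\psi(x)=b(\psi x,x)$.

\begin{Lemma}\label{lem:tangent}
Let $R=\kappa[[\tau]]$ for a field $\kappa$, and let $\theta=0$. Suppose $q\in\calQ(\alpha)$ and $\vol(\alpha)=\vol(\alpha_0)$. Then every $q'\in\calQ(\alpha)$ equals $q_\psi+\nu q$ for some $\psi\in\frA(\alpha)$ and $\nu\in R$.
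\end{Lemma}

\begin{proof}
The radical $V_0$ of $b$ is zero, unless $\kappa$ has characteristic $2$ and $n$ is odd. In that case it is spanned by $e_{m+1}$, and $\alpha(e_{m+1})\le0=\alpha_0(e_{m+1})$. On $V/V_0$, the norm induced by $\alpha_0$ is self-dual for $b$. The norm induced by $\alpha$ is at most its own dual, so its volume is at most that of the former. Since the total volumes agree, both inequalities are equalities. Thus $\alpha$ is self-dual on $V/V_0$, and $\alpha(e_{m+1})=0$ if $V_0\ne0$.

Choose a splitting basis $(f_i)$ for $\alpha$, with $f_1=e_{m+1}$ if $V_0\neq0$. In that case $q'(f_1)\in R$, and we subtract $q'(f_1)q$ from $q'$. Write $q'$ in this basis as in (\ref{eq:coeff}), and put
\[
c(x,y)=\sum_i\ell(uq_ix_i\bar y_i)+\sum_{i<j}\ell(q_{ij}x_i\bar y_j).
\]
Then $c(x,x)=q'(x)$, $c(V,V_0)=0$ and $v(c(x,y))\ge\alpha(x)+\alpha(y)$. By self-duality there are vectors $\psi(f_i)$ with $b(\psi(f_i),\cdot)=c(f_i,\cdot)$ and $\alpha(\psi(f_i))\ge\alpha(f_i)$. The $A$-linear map $\psi$ so defined lies in $\frA(\alpha)$, and $q_\psi=q'$.
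\end{proof}

\begin{Proposition}\label{prop:smooth}
a) The morphism $\omega$ is smooth over a neighborhood of the locus $\theta=0$.

b) Let $R$ be henselian local, with $\tau$ in its maximal ideal. Consider a periodic chain of $A$-modules $\calL_\rho$, finite free over $R$, with a hermitian quadratic form satisfying (\ref{eq:integral}). If its reduction to the residue field is similar to that of $(\Lambda_\rho,q_\rho,b_{\rho\sigma})$, then it is similar to $(\Lambda_\bullet,q)$.
\end{Proposition}

\begin{proof}
a) By homogeneity, $\omega$ is smooth over the locus where its differential at the identity is surjective. This locus is open and $\Gm$-stable in the plane with coordinates $\tau$ and $\theta/\tau$, which have degrees $2$ and $-1$. It contains the origin by Lemma \ref{lem:tangent} for $\alpha_0$. So it contains both axes.

b) Lift the image of each $e_j$ to $\calL_{d_j}$. By Nakayama's lemma this identifies $\calL_\bullet$ with $\Lambda_\bullet$. The form becomes an $R$-point of $\calQ$ whose reduction is a unit multiple of $q$. Now apply a).
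\end{proof}

The next lemma is a form of the splitting theorem of Bruhat and Tits \cite{BT}.

\begin{Lemma}\label{lem:normal}
Let $R$ be a complete discrete valuation ring with uniformizer $\tau$ and algebraically closed residue field, and suppose $u\ne\bar u$. If $q'\in\calQ$ and $v(\det\beta')=v(\det\beta)$, then $(\Lambda_\bullet,q')$ is similar to $(\Lambda_\bullet,q)$.
\end{Lemma}

\begin{proof}
We prove by induction on $n$ that every non-degenerate $q'\in\calQ(\alpha)$ satisfies
\[
v(\det\beta')\ge2\vol(\alpha)+2m+(n-2m)\,v(u-\bar u).
\]
We also prove that in case of equality, $\alpha$ has a splitting basis $(f_j)$ in which $q'$ is a unit times the standard form, with $\alpha(f_j)+\alpha(f_{j^*})=-1$ for $j\ne j^*$ and $\alpha(f_j)=0$ for $j=j^*$.

The case $n\le1$ is immediate. For $n\ge2$ there is an isotropic vector $f$, because the fraction field of $R$ is $C_1$. Choose $f'$ with $\beta'(f,f')=1$ and $\alpha(f')$ maximal. Then $\alpha(f)+\alpha(f')\le-1$. The inequality follows by induction, applied to the subquotient norm on $f^\perp/\langle f\rangle$.

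Suppose that equality holds, so that $\alpha(f)+\alpha(f')=-1$. Replacing $f'$ by $f'-q'(f')uf$ makes it isotropic and does not change $\alpha(f')$. The orthogonal projection $x\mapsto\beta'(x,f')f-\beta'(x,f)f'$ then lies in $\frA(\alpha)$. So the plane $\langle f,f'\rangle$ splits off, and the induction is complete.

For $\alpha=\alpha_0$, the numbers $\alpha(f_j)$ agree with the $d_j$ modulo $\ZZ$, up to order. Reordering and rescaling the hyperbolic pairs gives the required similitude.
\end{proof}

\subsection{The Unitary Group and its Parahoric Subgroups}\label{ss:parahoric}
Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields. Put $O=O_F$, with residue field $k$ and uniformizer $\pi$, and let $\pi_0=\pi\bar\pi$. Take $R=O_{F_0}$, $A=O_F$ and $u=\pi$. Then $q(x)=\phi(x,x)$ for a hermitian form $\phi$ on $F^n$. Every hermitian space with quasi-split unitary group is similar to this one.

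The group $\calG=\calG_R$ is a model of $\mathrm{GU}(\phi)$, and it is smooth by Proposition \ref{prop:smooth}. By \cite{BT}, which includes $p=2$, the building of $\mathrm U(\phi)$ is the set of maximal norms $\alpha$ with $q\in\calQ(\alpha)$. Up to conjugacy, every facet contains one of the norms $\alpha_0$. Thus $\calG$ is the stabilizer group scheme of $\alpha_0$, and the neutral components $\calG^\circ$ give all parahoric subgroups up to conjugacy.

After reordering the basis, the chain is modular exactly when it contains one of
\[
\bigoplus_jO_Fe_j\quad(n\text{ even}),\qquad\qquad\bigoplus_{j\le m}\pi O_Fe_j\oplus\bigoplus_{j>m}O_Fe_j .
\]
For odd $p$ these are the $\pi$-modular lattice and the self-dual lattice. We keep these names for $p=2$.

\section{Local Models and Toric Presentations}\label{s:local}

\subsection{Local Models}
For $R$ as in \S\ref{ss:chains}, let $\rmM_R$ be the functor whose $S$-points are the families of subbundles $\calF_\rho\subset\Lambda_\rho\otimes_R\calO_S$ of rank $n$ such that:
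\begin{enumerate}
\item each $\calF_\rho$ is $A$-stable;
\item the family is compatible with the transition maps and with the isomorphisms $u:\Lambda_\rho\to\Lambda_{\rho+1}$;
\item $q_\rho(\calF_\rho)=0$ and $b_{\rho\sigma}(\calF_\rho,\calF_\sigma)=0$.
\end{enumerate}
This is a closed subscheme of a finite product of Grassmannians, with an action of $\calG_R$.

In the setting of \S\ref{ss:parahoric}, put $\Mnv=\rmM_R\otimes_RO$. We impose no signature condition. Taking an eigenspace of $u$ on $\calF_0$ identifies the generic fiber with $\coprod_{s=0}^n\Gr(s,n)_F$. The \emph{local model} $\Mloc$ of signature $(n-s,s)$ is the normalization of the closure of $\Gr(s,n)_F$. For odd $p$ it is the local model of \cite{PR3}, which is normal by \cite{PZ}.

\subsection{Toric Presentations}
From now on, an equivariant projective morphism is understood to carry a linearized relatively ample line bundle. Let a diagonalizable group $D$ act on an $O$-scheme $Y$ of finite type. We say that $Y$ \emph{has a quotient} $Y/D$ if the stabilizers are finite and there is an invariant affine morphism $Y\to Y/D$ with $\calO_{Y/D}=\calO_Y^D$. The geometric fibers are then orbits. So near the image of a point $y$ there are homogeneous units of every degree which is trivial on the stabilizer of $y$.

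\begin{Lemma}\label{lem:quot}
If $Y$ has a quotient and $Y_1\to Y$ is equivariant and projective, then $Y_1$ has a quotient, projective over $Y/D$.
\end{Lemma}

\begin{proof}
Write $Y_1=\Proj\mathcal R$ and work locally on $Y/D$. At any point of $Y_1$, some $D$-homogeneous element of $\mathcal R_{>0}$ is non-zero. A power of it, multiplied by a homogeneous unit, is $D$-invariant. So $\Proj\mathcal R^D$ is the quotient.
\end{proof}

For integers $h,N\ge1$ and a positive power $\gamma$ of $\pi$, put
\begin{equation}\label{eq:V}
\VV=\Spec O[\lambda_1,\dots,\lambda_h]/\big((\lambda_1\cdots\lambda_h)^N-\gamma\big),\qquad D=\{t\in\Gm^h\mid t_h^N=1\}.
\end{equation}
The group $D$ acts by $\lambda_j\mapsto t_{j-1}t_j^{-1}\lambda_j$, where $t_0=1$. The generic fiber $\VV_F$ is a $D$-torsor.

\begin{Definition}
Let $M$ be a projective $O$-scheme with an action of a smooth affine group scheme $H$. Let $(\VV,D)$ be a finite product of pairs (\ref{eq:V}). A \emph{toric presentation} of $(M,H)$ over $\VV$ is a scheme $Y$ with an action of $H\times D$ and an equivariant morphism $Y\to M\times\VV$, such that:
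\begin{enumerate}
\item this morphism is an isomorphism on generic fibers;
\item $Y\to\VV$ is smooth;
\item $Y$ has a quotient $Y/D$, which is projective over $M$.
\end{enumerate}
\end{Definition}

A smooth $M$ is its own presentation, over the empty product. Since $Y$ is flat over $O$, the notion depends only on the closure of the generic fiber in $M$.

\section{Broken Orbits}\label{s:broken}

\subsection{The Statement}\label{ss:statement}
Fix $N$ and $\gamma$ as above. For a $\Gm$-action, a function $f$ has degree $i$ if $f(tx)=t^if(x)$. Let
\[
B=\Spec O[a,c]/(ac-\gamma),\qquad\deg a=N,\quad\deg c=-N.
\]
For a $B$-scheme, the superscripts $+$ and $-$ denote the fibers over the $O$-points $(a,c)=(\gamma,1)$ and $(1,\gamma)$. The subscript $o$ denotes the geometric fiber over $\pi=a=c=0$. The only $\Gm$-stable open neighborhood of $o$ is $B$ itself.

Let $\Gm$ act on a projective space over $B$, with homogeneous coordinates $z_\iota$ of weights $\mathrm{wt}(\iota)\in\{1,\dots,h\}$. Let $H$ be a smooth affine $B$-group with a compatible $\Gm$-action, which acts linearly and $\Gm$-equivariantly on these coordinates. Let $M$ be a closed subscheme of the projective space, stable under $\Gm$ and $H$. We assume:
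\begin{itemize}
\item[(H1)] $\calO(H)$ is generated over $\calO(B)$ by homogeneous elements of degree $\le0$.
\item[(H2)] At every $\Gm$-fixed point $x$ of $M_o$, the image of $\Lie H_o$ contains the part of $T_xM_o$ dual to functions of negative degree.
\item[(H3)] The action of $\mu_N$ on $M^-$ and $H^-$ is induced by a homomorphism $\mu_N\to H^-$.
\end{itemize}

\begin{Theorem}\label{thm:broken}
Suppose $(M^-,H^-)$ has a toric presentation $Y'$ over $\VV'$, with group $D'$. Then $(M^+,H^+)$ has a toric presentation $Y$ over $\VV\times\VV'$, with $(\VV,D)$ as in (\ref{eq:V}).

More precisely, $Y$ is a locally closed subscheme of the scheme of tuples
\[
(\lambda,x_0,\dots,x_h,y')\in\VV\times M^{h+1}\times Y'
\]
in which $x_0\in M^+$ and $x_h\in M^-$ is the image of $y'$. An element $t\in D$ acts on $x_j$ by $t_j$, and on $y'$ by $t_h$ through (H3). If $\lambda_j=0$, then $x_j$ is not a $\Gm$-fixed point.
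\end{Theorem}

We may replace $M$ by the closure of its generic fiber, since this preserves the hypotheses. So we assume that $M$ is flat over $O$.

\subsection{Crossing One Weight}
Let $U_j\subset M$ be the open set on which either $a\ne0$ or some coordinate of weight $\ge j$ is non-zero. Thus $U_1=M$ and $U_{h+1}=\{a\ne0\}$. By (H1), functions of positive degree on $H$ vanish where $a=0$. There $H$ acts by block triangular matrices. Hence each $U_j$ is $H$-stable.

Put $\wti B=\Spec O[\lambda,a',c]/(\lambda^Na'c-\gamma)$, with the two maps to $B$
\[
\pr=(\lambda^Na',c),\qquad\pr'=(a',\lambda^Nc).
\]
The map $\pr'$ is flat. By (H1) and flatness, the map $g\mapsto\lambda^{-1}\cdot g$ given by the $\Gm$-action extends across $\lambda=0$ to a homomorphism $\pr^*H\to\pr'^*H$, $g\mapsto g'$.

Fix $j$, and let $S$ be the homogeneous coordinate ring of $M$. Let $\wti S\subset S[\lambda^{\pm1}]$ be generated over $S$ by
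\[
\lambda,\qquad a'=\lambda^{-N}a,\qquad z'_\iota=\lambda^{j-\mathrm{wt}(\iota)}z_\iota .
\]
It defines a sheaf of algebras on $U_j$ of the form $\bigoplus_{i\in\ZZ}\mathcal I_i\lambda^{-i}$, with $\mathcal I_i=\calO$ for $i\le0$. Let $\pr:\wti U_j\to U_j$ be its relative spectrum. It is flat over $O$.

Over $U_{j+1}$ the function $\lambda$ is invertible, and $\wti U_j$ is $\Gm\times U_{j+1}$ there. The rest of $U_j$ is covered by the affine charts $U=\{z_\iota\ne0\}$ with $\mathrm{wt}(\iota)=j$. The ring of $\wti U=\pr^{-1}(U)$ is generated by $\lambda$ and the functions
\[
f\quad\text{and}\quad f'=\lambda^{-\deg f}f,\qquad f\in\calO(U)\text{ homogeneous}.
\]
So the primed coordinates define a morphism $\pr':\wti U_j\to M$. We write points of $\wti U_j$ as $(\lambda,x,x')$, where $x=\lambda x'$ if $\lambda\neq0$. The groups $\pr^*H$ and $\Gm^2$ act by
\[
g(\lambda,x,x')=(\lambda,gx,g'x'),\qquad(t,t')(\lambda,x,x')=(tt'^{-1}\lambda,tx,t'x').
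\]

Let $W_j=\pr'^{-1}(U_{j+1})$. It is stable under both groups. It is the complement of the zero locus of $\bigoplus_{i>0}\mathcal I_i\lambda^{-i}$. Its quotient by the second factor $\Gm$ is therefore
\begin{equation}\label{eq:blowup}
W_j/\Gm=\Proj\bigoplus_{i\ge0}\mathcal I_i,
\end{equation}
a weighted blow-up of $U_j$.

\begin{Proposition}\label{prop:wall}
The morphism $[\wti U_j/H]\to\wti B\times_{\pr',B}[M/H]$ induced by $\pr'$ is smooth.
\end{Proposition}

\begin{proof}
After an unramified base change we may assume that $k$ is algebraically closed. Where $\lambda\ne0$ the morphism is an open immersion. The non-smooth locus in $\wti U_j$ is closed and $\Gm^2$-stable. On $\wti U\cap\{\lambda=0\}$, the ring is generated by the $f$ with $\deg f\le0$ and the $f'$ with $\deg f>0$. So under $(t^{-1},t)$, as $t\to0$, each closed point tends to a point $\tilde x=(0,x,x)$ with $x\in M_o$ fixed. It suffices to prove smoothness at such a point.

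Choose homogeneous $f_1,\dots,f_l\in\calO(U)$ of negative degrees which give a basis of the negative part of the cotangent space of $M_o$ at $x$. Let $Z\subset U$ and $\wti Z\subset\wti U$ be the zero schemes of $f_1,\dots,f_l$.

\emph{Step 1: $Z\to[M/H]$ is smooth at $x$, and $\wti Z\to[\wti U_j/H]$ is smooth at $\tilde x$.} The action map $H\times_BZ\to M$ is isomorphic to the projection $\{(g,y)\mid g^{-1}y\in Z\}\to M$. Near $(1,x)$ the source is cut out in the smooth $M$-scheme $H\times_BM$ by the $l$ equations $f_i(g^{-1}y)=0$. Their differentials along $H_o$ are independent by (H2), so the Jacobian criterion applies. The argument for $\wti Z$ is the same. In particular $Z$ is flat over $O$ at $x$.

\emph{Step 2: $\pr'$ induces an isomorphism $\wti Z\to\wti B\times_{\pr',B}Z$ near $\tilde x$.} Let $C$ be the ring obtained from $\calO(U)$ by inverting the degree zero functions which are non-zero at $x$. Its unique maximal homogeneous ideal $\frm$ is the ideal of $x$. Let $C'\subset C$ be the subring generated by $c$, the $f_i$ and $C_{\ge0}$.

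Elements of $C'$ generate $\frm/\frm^2$, so $C=C'+\frm^e$ for all $e$. Each $C_i$ is a finite module over the local ring $(C_0,\frm_0)$. By Krull's intersection theorem, $(\frm^e)_i\subset\frm_0C_i$ for $e$ large. Nakayama's lemma now gives $C=C'$.

It follows that the ring of $\wti Z$, localized in the same way, is generated by $\lambda$, $c$ and the primed functions. So our map is a closed immersion near $\tilde x$. It is an isomorphism on generic fibers, where $\lambda$ is invertible. Its target is flat over $O$ at the point considered, by Step 1 and the flatness of $\pr':\wti B\to B$. Hence it is an isomorphism there.

By the two steps, the first arrow and the composite in
\[
\wti Z\longrightarrow[\wti U_j/H]\longrightarrow\wti B\times_{\pr',B}[M/H]
\]
are smooth at $\tilde x$. So the second arrow is smooth at $\tilde x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:broken}}
Put $Y_0=M^+$ and $Y_j=Y_{j-1}\times_{U_j}W_j$, mapping to $U_{j+1}$ by $\pr'$. Its points are the tuples $(x_0,\lambda_1,x_1,\dots,\lambda_j,x_j)$ with $x_0\in M^+$ and $(\lambda_i,x_{i-1},x_i)\in W_i$. The torus $\Gm^j$ acts, with $t_i$ moving $x_i$. By (\ref{eq:blowup}), Lemma \ref{lem:quot} and induction, $Y_j$ has a quotient which is projective over $M^+$.

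The same fiber product of copies of $\wti B$ is
\[
B_j=\Spec O[\lambda_1,\dots,\lambda_j,a_j]/\big((\lambda_1\cdots\lambda_j)^Na_j-\gamma\big),\qquad a_j=a(x_j).
\]
We claim that $Y_j\to B_j\times_B[U_{j+1}/H]$ is smooth. This is clear for $j=0$. For $j>0$ it factors as
\[
Y_j=Y_{j-1}\times_{[U_j/H]}[W_j/H]\longrightarrow B_{j-1}\times_B[W_j/H]\longrightarrow B_j\times_B[U_{j+1}/H].
\]
The first arrow is smooth by induction, and the second by Proposition \ref{prop:wall}.

On $Y_h$ the function $a_h$ is a unit of character $t_h^N$. The subscheme $Y^\flat=\{a_h=1\}$ is therefore $D$-stable, and $Y^\flat/D=Y_h/\Gm^h$. By base change, $Y^\flat\to\VV\times[M^-/H^-]$ is smooth. Put $Y=Y^\flat\times_{M^-}Y'$. Then both arrows in
\[
Y\longrightarrow\VV\times[Y'/H^-]\longrightarrow\VV\times\VV'
\]
are smooth. The generic fiber of $Y$ is $M^+_F\times\VV_F\times\VV'_F$.

For $g\in H^+$ define $g_0=g$ and $g_j=(g_{j-1})'$, using $\lambda_j$. Let $g$ act on $x_j$ by $g_j$ and on $y'$ by $g_h\in H^-$. This commutes with $D\times D'$, as one checks on the generic fiber. The quotient $Y/D'=Y^\flat\times_{M^-}(Y'/D')$ is projective over $Y^\flat$. So Lemma \ref{lem:quot} gives the quotient by $D\times D'$.

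Finally, suppose $\lambda_j=0$. Then $x_j$ has a non-zero coordinate of weight $j$ and lies in $U_{j+1}$. So it is not fixed.\qed

\begin{Corollary}\label{cor:stab}
Suppose that $N=1$, that $D'$ acts freely on $Y'$, and that the stabilizer of every non-fixed point of $M$ lies in $\mu_e$. Then all stabilizers of $D\times D'$ on $Y$ lie in $D[e]$.
\end{Corollary}

\begin{proof}
Let $t$ fix a point. If $\lambda_j\ne0$ then $t_j=t_{j-1}$. If $\lambda_j=0$ then $t_j\in\mu_e$. Since $t_0=1$, all $t_j$ lie in $\mu_e$. Since $t_h=1$, the component in $D'$ is trivial.
\end{proof}

\section{Two Degenerations}\label{s:two}

Put $\zeta=\bar\pi/\pi$ and $A'=O[u]/((u-1)(u-\zeta))$. Let $\Lambda=A'^n$ with the standard form $q$. Let $\calG'$ be its group of similitudes, and $\rmM'$ the scheme of $A'$-stable $q$-isotropic subbundles of rank $n$ in $\Lambda$.

\subsection{Removing the Lattice Chain}\label{ss:first}
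Take $\gamma=\pi$ and $N$ as in \S\ref{ss:gradings}. Over $R=\calO(B)$ consider
\[
A=R[u]/\big((u-a)(u-\zeta a)\big).
\]
Here $\tau=\zeta a^2$, and
\[
\theta=(1+\zeta)a=\frac{\pi+\bar\pi}{\pi_0}\,c\,\tau .
\]
So $\tau$ divides $\theta$, and both $\tau$ and $\theta/\tau$ vanish at $o$. Put $M=\rmM_R$ and $H=\calG_R$. The gradings of \S\ref{ss:gradings}, multiplied by $N$, give $\Gm$-actions on $M$ and $H$. We embed $M$ by Pl\"ucker and Segre coordinates, and shift their weights to make them positive integers.

By construction $(M^+,H^+)=(\Mnv,\calG_O)$. At $a=1$ the element $u$ is a unit, so all the $\Lambda_\rho$ coincide. Hence $(M^-,H^-)=(\rmM',\calG')$.

\begin{Proposition}\label{prop:first}
The pair $(M,H)$ satisfies the hypotheses of \S\ref{ss:statement}.
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:smooth}, $H$ is smooth over a $\Gm$-stable neighborhood of $o$, hence over $B$. Its ring is generated by the coordinates of $g^{\pm1}\in\frA$ and by $\nu^{\pm1}$. These have degree $\le0$ by Lemma \ref{lem:grading} a), which gives (H1). Condition (H3) is empty for $N=1$. For $N=2$, an element $t\in\mu_2$ acts by the isometry $e_j\mapsto t^{2w_j}e_j$.

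We turn to (H2). The fiber at $o$ is also the reduction modulo $\tau$ of the chain over $\bar k[[\tau]]$ with $\theta=0$. For the rest of this proof $\Lambda_\rho\subset V=\bar k((u))^n$ denotes that chain. Let $x=(\calF_\rho)$ be a fixed point. Define $\calL_\rho$ so that $u\calL_\rho$ is the preimage of $\calF_\rho$ in $\Lambda_\rho$. The $\calL_\rho$ form a chain of graded lattices; let $\alpha$ be its norm. Each $\calL_\rho$ has the same covolume as $\Lambda_\rho$, so $\vol(\alpha)=\vol(\alpha_0)$. The isotropy conditions say that $q\in\calQ(\alpha)$.

A tangent vector at $x$ gives compatible $\bar k[[u]]$-linear maps $\calL_\rho\to V/\calL_\rho$. Lifting their values on a splitting basis for $\alpha$, we find one endomorphism $\varphi$ of $V$ which induces them all. The deformed lattices are $(1+\epsilon\varphi)\calL_\rho$, where $\epsilon^2=0$. Their isotropy conditions say that $q_\varphi\in\calQ(\alpha)$.

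Subtracting an element of $\frA(\alpha)$ from $\varphi$ does not change the tangent vector. By Lemma \ref{lem:tangent} we may therefore assume that $q_\varphi=\nu q$.

The tangent vectors dual to functions of negative degree are those given by maps of positive degree. If ours is homogeneous of positive degree, we may replace $\varphi$ and $\nu$ by their components of that degree. By Lemma \ref{lem:grading} a), $\varphi$ then preserves every $\Lambda_\rho$. So $(\varphi,\nu)$ reduces to an element of $\Lie H_o$ which maps to the given vector.
\end{proof}

\subsection{Separating the Two Branches}
Over a split algebra $O\times O$, the standard module is a hyperbolic sum $L\oplus L^*$. A stable maximal isotropic subbundle is determined by its part in $L$, which is arbitrary. If $p$ is odd then $A'$ is split, so $\rmM'=\coprod_s\Gr(s,n)_O$ is smooth. If $p=2$ then $\zeta\equiv1\bmod\pi$, and we need a second degeneration.

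\begin{Proposition}\label{prop:second}
Let $p=2$, and write $\zeta-1=\eta\gamma$, with $\eta$ a unit and $\gamma$ a power of $\pi$. Then $(\rmM',\calG')$ has a toric presentation $Y'$ over $\VV'=\{\lambda'_1\cdots\lambda'_{h'}=\gamma\}$, for some $h'$, on which the torus $D'$ acts freely.
\end{Proposition}

\begin{proof}
\emph{Case 1: $n$ is even.} Take this $\gamma$ and $N=1$. Over $R=\calO(B)$ put
\[
A=R[u_1]/\big(u_1(u_1-\eta a)\big),\qquad\deg u_1=1.
\]
Give $A^n$ the standard form, with all $e_j$ in the same degree. Let $H$ be its group of similitudes, and $M$ the scheme of $A$-stable isotropic subbundles of rank $n$. Setting $u=1+u_1$ identifies $(M^+,H^+)$ with $(\rmM',\calG')$. The algebra $A^-$ is split, so $M^-$ is smooth.

When all $d_j=-1/2$, the chain consists of the multiples $u^kA^n$. In that case $\frA$, $\calQ$ and $\rmM_R$ are simply the endomorphisms, the forms and the stable isotropic subbundles of $A^n$. So the fiber at $o$ of the present family equals that of \S\ref{ss:first} for these $d_j$. The proof of Proposition \ref{prop:first} now shows that $H$ is smooth and that (H1) and (H2) hold.

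The module $A^n$ has a basis in two consecutive degrees. So a subspace stable under $\mu_e$ with $e\ge2$ is graded, and non-fixed points of $M$ have trivial stabilizer. We conclude by Theorem \ref{thm:broken} and Corollary \ref{cor:stab}.

We record one more fact. On the generic fiber, the map $x_h:Y'\to M^-$ sends $\calF$ to its eigenspace $(u-\zeta)\calF$. So this eigenspace extends to a subbundle $\mathcal W$ of the constant bundle $(u-\zeta)\Lambda$ on $Y'$. By flatness $\mathcal W$ is equivariant.

\emph{Case 2: $n$ is odd.} Let $\Lambda^\sharp$ be the standard $A'$-module of rank $n+1$. Let $\calG^\sharp$, $Y^\sharp$ and $\mathcal W$ be the corresponding objects from Case 1. Denote by $e_+,e_-$ the middle hyperbolic pair, and put
\[
e=ue_++e_-,\qquad f=\bar ue_++e_-.
\]
Then $q(e)=1$, $q(f)=-1$ and $\beta(e,f)=0$. So we may identify $\Lambda$ with $f^\perp$, and $\Lambda^\sharp=\Lambda\oplus A'e_+$. Let $Y'\subset Y^\sharp$ be the closed subscheme on which $(u-\zeta)f\in\mathcal W$. We check that it has the required properties.

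\emph{Smoothness.} The Lie algebra of $\calG^\sharp$ contains the maps
\[
x\mapsto\beta(x,e_+)z+\beta(x,z)e_+\quad(z\in\Lambda),\qquad x\mapsto\beta(x,e_+)e_+,
\]
and the coordinate projection onto $\langle e_1,\dots,e_m,e_+\rangle$. They send $f$ to $-z$, $-e_+$ and $\bar ue_+$, which span $\Lambda^\sharp$ over $O$. So $g\mapsto(u-\zeta)gf$ is a smooth morphism $\calG^\sharp\to(u-\zeta)\Lambda^\sharp$. Its base change to the total space of $\mathcal W$ is isomorphic to $\calG^\sharp\times Y'$. Hence $Y'$ is smooth over $\VV'$.

\emph{The map to $\rmM'$.} Let $\calF^\sharp$ be the universal subbundle on $Y'$. By flatness it contains $(u-\zeta)f$. Since it is isotropic, $\calF^\sharp\cap\Lambda$ is the kernel of $b(\cdot,f)$ on $\calF^\sharp$. This functional is nowhere zero, since otherwise $f$ would lie in $(\calF^\sharp)^\perp=\calF^\sharp$, while $q(f)=-1$. So $\calF^\sharp\cap\Lambda$ is a subbundle of rank $n$, and it defines $Y'\to\rmM'$. On the generic fiber $\calF^\sharp=(\calF^\sharp\cap\Lambda)\oplus\langle(u-\zeta)f\rangle$, so $Y'_F=\rmM'_F\times\VV'_F$.

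\emph{The group action.} The stabilizer $\mathcal P$ of $\Lambda$ in $\calG^\sharp$ preserves $A'f$, so it acts on $Y'$. To extend $(g,\nu)\in\calG'$ to $\Lambda^\sharp$ is to choose the image $y$ of $e_+$, subject to
\[
\beta(y,gx)=\nu\beta(e_+,x)\quad(x\in\Lambda),\qquad q(y)=0.
\]
The linear conditions have the solutions $y=y_0+\xi f$, with $\xi=\xi_0+\xi_1u$ arbitrary. The last condition is then a monic quadratic equation in $\xi_0$. Hence $\mathcal P\to\calG'$ is faithfully flat. Its kernel is flat and acts trivially on $Y'_F$, hence on $Y'$. So $\calG'$ acts on $Y'$.

Finally, $Y'$ is closed and $D'$-stable in $Y^\sharp$. So the action of $D'$ is free and has a projective quotient.
\end{proof}

\begin{Theorem}\label{thm:presentation}
The pair $(\Mnv,\calG_O)$ has a toric presentation $Y$ over $\VV\times\VV'$. Here $\VV=\{(\lambda_1\cdots\lambda_h)^N=\pi\}$, and $\VV'$ is as in Proposition \ref{prop:second} for $p=2$ and is omitted for odd $p$. If the chain is modular, then $N=1$ and all stabilizers lie in $D[2]=\mu_2^{h-1}$.
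\end{Theorem}

\begin{proof}
Combine Theorem \ref{thm:broken} with Propositions \ref{prop:first} and \ref{prop:second}. In the modular case, Lemma \ref{lem:grading} b) shows that each $\Lambda_\rho$ has at most three consecutive weights. So a subspace stable under $\mu_e$ with $e\ge3$ is graded. Now apply Corollary \ref{cor:stab}.
\end{proof}

\section{The Resolution $\Mreg$}\label{s:res}

\subsection{Local Charts}\label{ss:charts}
Let $Y$ be any toric presentation of a pair $(M,H)$, over $\VV$ and with group $D$. Choose a finite subgroup scheme $\Gamma\subset D$ which contains all stabilizers and is such that $D/\Gamma$ is a torus. Then $Y/\Gamma\to Y/D$ is a torsor under the split torus $D/\Gamma$. So an $H\times D$-equivariant modification of $Y/\Gamma$ descends to an $H$-equivariant modification of $Y/D$, and thus of $M$. Zariski locally, the two differ by a torus factor.

Let $y\in Y$ be a closed point. Near $y$, choose $\Gamma$-homogeneous functions which are \'etale coordinates over $\VV$. Also choose homogeneous units $\upsilon_1,\dots,\upsilon_l$ whose characters cut out the stabilizer of $y$ inside the stabilizer of its image in $\VV$. Let $\Gamma$ act trivially on $\Gm^l$, with coordinates $s_i$. The \'etale coordinates and the functions $s_i\upsilon_i$ define, near $y$, an equivariant \'etale morphism
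\begin{equation}\label{eq:chart}
Y\times\Gm^l\longrightarrow\VV\times\mathbb A^t .
\end{equation}
Here $\Gamma$ acts on the coordinates $y_1,\dots,y_t$ of $\mathbb A^t$ by characters.

This morphism preserves the stabilizers of the points over $y$. By Luna's fundamental lemma \cite{AT}, near these points it is the base change of an \'etale morphism between the quotients by $\Gamma$. The constructions below commute with such base change and with adding a torus factor. So we may check their local properties on $\VV\times\mathbb A^t$.

\subsection{The Modular Case}

\begin{Proposition}\label{prop:modular}
If the chain is modular, then $\Mnv$ has a $\calG$-equivariant semi-stable modification over $O$.
\end{Proposition}

\begin{proof}
Take $Y$ from Theorem \ref{thm:presentation} and $\Gamma=\mu_2^{h-1}$. Write $t_1,\dots,t_{h-1}$ for the basic characters of $\Gamma$, and $t_h=1$. For $j=1,\dots,h-1$ in turn, blow up the fixed subscheme of the $j$-th factor $\mu_2$ and then divide by that factor. The result is an equivariant modification of $Y/\Gamma$. Let $\calX\to\Mnv$ be its descent.

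By the description of $Y$ in Theorem \ref{thm:broken}, each function in (\ref{eq:chart}) can be chosen to come from one of the points $x_i$ or from $Y'$. So each coordinate $y_\iota$ has one of the characters $t_1,\dots,t_h$. The factor $\VV'$ is flat with trivial action, and we suppress it for now.

We claim that before the $j$-th step the charts have the form
\[
\Spec O[\xi_\bullet,\lambda_j,\dots,\lambda_h,y_\bullet]\big/\big(\lambda_j\cdots\lambda_h\textstyle\prod_i\xi_i-\pi\big),
\]
with the following characters. The $\xi_i$ are invariant, $\lambda_j$ has character $t_j$, and $\lambda_i$ has character $t_{i-1}t_i$ for $i>j$. Each $y_\iota$ has one of the characters $t_j,\dots,t_h$.

This holds for $j=1$. The $j$-th center is cut out by $\lambda_j$, $\lambda_{j+1}$ and the $y_\iota$ of character $t_j$. Consider the chart of the blow-up belonging to one of these generators, say $z$. On its quotient by $\mu_2$, the generators are replaced by $z^2$ and by their ratios to $z$. We have
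\[
\lambda_j\lambda_{j+1}=z^2\cdot(\lambda_j/z)\cdot(\lambda_{j+1}/z),
\]
and $z^2$ is a new $\xi$. There are three cases.
\begin{itemize}
\item If $z=\lambda_j$, then $\lambda_{j+1}/z$ has character $t_{j+1}$, and the $y_\iota/z$ are invariant.
\item If $z=\lambda_{j+1}$, then $\lambda_j/z$ and the $y_\iota/z$ have character $t_{j+1}$.
\item If $z$ is one of the $y_\iota$, then $\lambda_{j+1}/z$ has character $t_{j+1}$, the ratio $\lambda_j/z$ is another new $\xi$, and the other ratios are invariant.
\end{itemize}
Each case has the claimed form for $j+1$. After the last step the charts are semi-stable.

The strict transforms of the divisors $\lambda_i=0$ and the exceptional divisors have as images $2h-1$ Cartier divisors on $\calX$. They are $\calG$-stable and their sum is the special fiber. In each chart, each of them is empty or is given by a single factor of $\pi$. Restoring $\VV'$, we see that these divisors and the divisors $\lambda'_i=0$ define a smooth $\calG$-invariant morphism from $\calX$ to the quotient stack of
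\[
\{\xi_1\cdots\xi_{2h-1}=\pi\}\times\{\lambda'_1\cdots\lambda'_{h'}=\gamma\}
\]
by its torus. For odd $p$ there is no second factor and we are done. For $p=2$, this toric $O$-scheme corresponds to the lattice polytope
\[
\{0\le x_1\le\dots\le x_{2h-2}\le1\}\times\{0\le x'_1\le\dots\le x'_{h'-1}\le v(\gamma)\}.
\]
Cut it by all hyperplanes on which a coordinate, or a difference of two coordinates, is an integer. This is the standard alcove triangulation, which is regular and unimodular. It defines a semi-stable toric modification, whose pull-back to $\calX$ is the required scheme.
\end{proof}

\subsection{The General Case}

\begin{Proposition}\label{prop:torify}
If $(M,H)$ has a toric presentation, then $M$ has an $H$-equivariant modification which is log smooth over $O$.
\end{Proposition}

\begin{proof}
Keep the notation of \S\ref{ss:charts}, and write $\lambda_i$ for all the coordinates of $\VV$. For each character $\chi$ of $\Gamma$, choose a monomial $\xi_\chi$ in the $\lambda_i$ of character $\chi^{-1}$. Put
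\[
\mathcal J_\chi=\xi_\chi\cdot(\calO_Y)_\chi\subset\calO_{Y/\Gamma}.
\]
This ideal is stable under $H\times D$ and trivial on the generic fiber. We show that the normalized blow-up of $\prod_\chi\mathcal J_\chi$ is log smooth. We may take $Y=\VV\times\mathbb A^t$.

A chart of the blow-up is given by choosing, for each $\chi$, a monomial $\mu_\chi$ in the $\lambda_i$ and $y_j$ of character $\chi$, with $\mu_1=1$. Its ring is generated by the fractions $\mu/\mu_\chi$, where $\mu$ runs over the monomials of character $\chi$.

Let $J$ be the set of $j$ such that $y_j$ occurs in no $\mu_\chi$. For $j\in J$ put $y'_j=y_j/\mu_{\chi_j}$, where $\chi_j$ is the character of $y_j$. Substitute $y_j=y'_j\mu_{\chi_j}$. Every fraction becomes a monomial in the $y'_j$ times a fraction of the same kind which involves no $y_j$ with $j\in J$. Let $\Pi$ be the monoid generated by $\pi$ and the fractions of the latter type. The chart is then
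\[
\mathbb A^J\times\Spec O[\Pi]/([\pi]-\pi).
\]

Each $y_j$ with $j\notin J$ divides some $\mu_\chi$, and $\xi_{\chi^{-1}}/\mu_\chi\in\Pi$. So inverting $\pi$ turns $\Pi$ into the group $\Pi^{\rm gp}$ of all invariant Laurent monomials in $\pi$, the $\lambda_i$ and these $y_j$. The quotient $\Pi^{\rm gp}/\pi^\ZZ$ is an extension of a free abelian group by the character group of the torus $D/\Gamma$. So it is torsion-free.

The normalized chart is therefore obtained by saturating $\Pi$, and it is log smooth by Kato's criterion. Its log structure is trivial exactly on the generic fiber. Hence it is the log structure defined by the special fiber \cite[Theorem 11.6]{Ka}.
\end{proof}

\begin{Proposition}\label{prop:KKMS}
Let $\calX$ be projective and log smooth over $O$, with an action of a smooth affine group scheme $H$.

a) There is an equivariant modification $\calX'\to\calX$ which is regular and log smooth, and whose reduced special fiber is a union of $H$-stable smooth divisors $E_1,\dots,E_l$ crossing normally.

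b) There is $e\ge1$ such that $\calX'\otimes O_L$ has an equivariant semi-stable modification for every finite extension $L/F$ of ramification index $e$.
\end{Proposition}

\begin{proof}
a) A log regular scheme has a resolution by log blow-ups which is functorial for strict smooth morphisms; see \cite{Ni} and \cite[\S3.4]{IT}. Functoriality for the action and projection maps $H\times\calX\to\calX$ makes it equivariant. Then blow up the strata of the boundary in order of increasing dimension. This is also equivariant, and it produces the $E_i$.

b) Splitting the $E_i$ according to multiplicity, we may write $\mathrm{div}(\pi)=\sum n_iE_i$. By \cite[Chapter III, Theorem 4.1]{KKMS}, some dilation of any rational polytope has a regular unimodular triangulation. Choose $e$ so that $\{x\in\mathbb R_{\ge0}^l\mid\sum n_ix_i=e\}$ has one. The triangulation defines a log blow-up of the normalization of $\calX'\otimes O_L$. It is equivariant, because it is defined in terms of the $E_i$. It is log smooth, its characteristic monoids are free, and a uniformizer of $L$ is the sum of their generators. So it is semi-stable.
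\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In the modular case use Proposition \ref{prop:modular}. In general use Theorem \ref{thm:presentation} with Propositions \ref{prop:torify} and \ref{prop:KKMS}. In both cases we get a regular flat modification of $\Mnv$. Let $\Mreg$ be its connected component with generic fiber $\Gr(s,n)_F$. Being normal and flat, it maps to $\Mloc$.
\end{proof}

\section{Application to Shimura Varieties}\label{s:Shimura}

We return to the notation of the introduction, with $F_0=\QQ_p$ and $F=K_1$. After scaling $\phi$, we identify $\phi(x,x)$ with $q$ at $p$. Let $\langle\,,\rangle$ be the alternating form on $W$ which defines the PEL datum. Following \cite[Chapter 6]{RZ}, let $\calA^{\rm naive}_\bK$ be the moduli scheme over $O$ of the following data, up to prime-to-$p$ isogeny:
\begin{enumerate}
\item a periodic chain of abelian schemes $A_\rho$ of dimension $n$ with $O_K$-action, whose transition isogenies have the degrees prescribed by $\Lambda_\bullet$;
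\item a quasi-polarization $\lambda$, up to $\ZZ_{(p)}^\times$, inducing conjugation on $K$;
\item a $K^p$-level structure.
\end{enumerate}
Whenever $\xi\in K^\times$ satisfies $\langle\xi\Lambda_\rho,\Lambda_\sigma\rangle\subset\ZZ_p$, we require $\lambda\circ\xi:A_\rho\to A_\sigma^\vee$ to be an isogeny, with $p$-degree the discriminant of this pairing.

This scheme is finite over a product of Siegel moduli schemes. The variety $\Sh_\bK(G,X)\otimes_EK_1$ is open and closed in its generic fiber. Let $\calA^{\rm flat}_\bK$ be its closure and $\calA^{\rm loc}_\bK$ the normalization.

The isogenies give the forms $b_{\rho\sigma}$ on de Rham homology. For odd $p$ we also get $q_\rho(x)=\frac12b_{\rho\rho}(x,x)$. For $p=2$ this division needs an argument.

We use the following results of Kim and Madapusi Pera \cite[\S1 and Proposition 2.4]{KM}, which are valid for $p=2$. Let $X_0$ be a $p$-divisible group over a finite field, with Dieudonn\'e module $\mathbb D_0$. Suppose that the Tate module of a lift of $X_0$ to some $O_L$ carries Galois invariant integral tensors, with connected reductive stabilizer. Then the corresponding crystalline tensors are integral, and their stabilizer $J\subset\mathrm{GL}(\mathbb D_0)$ is reductive. The lift is \emph{$J$-adapted}, which implies that its de Rham tensors are integral. Moreover, the $J$-adapted lifts, over all $O_L$, are exactly the points of a formally smooth quotient $R_J$ of the universal deformation ring of $X_0$.

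\begin{Lemma}\label{lem:even}
Let $(R,\frm)$ be a reduced complete noetherian local ring, flat over $\ZZ_2$, with finite residue field. Let $X$ be a $2$-divisible group over $R$. Suppose a homomorphism $X\to X^\vee$ induces an even symmetric form $b$ on the Tate modules over $R[1/2]$. Then $\frac12b(x,x)$ is integral on $\mathbb D_0$ and on $\mathbb D(X)(R)$. This quadratic form is respected by the crystalline trivialization over $R/(2,\frm^2)$.
\end{Lemma}

\begin{proof}
Replace $X$ by $X\times X^\vee$, and add the hyperbolic form to $b\oplus0$. The new form is even and perfect, and it restricts to $b$. So we may assume that $b$ is perfect.

Let $q=\frac12b(x,x)$, and let $q^*$ be the dual quadratic form. At each $O_L$-point, the neutral component of the similitude group of $q$ on the Tate module is reductive over $\ZZ_2$. It contains the Galois image once $L$ is enlarged. We define it by tensors, one of which is $q\otimes q^*$. As $b$ is perfect, a realization of $q\otimes q^*$ is integral only if that of $q$ is.

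It follows that $q$ is integral on $\mathbb D_0$. The group $J$ is the neutral component of its similitude group, so it does not depend on the point. Enlarging the residue field, we find that all $O_L$-points of $R$ are $J$-adapted. Since $R$ is reduced and flat, $X$ is pulled back from $R_J$.

Over $R_J$, the coefficients of $q$ lie in $R_J[1/2]$ and are integral at all $O_L$-points. So they lie in the power series ring $R_J$. The form $b$ is horizontal, and the module of continuous differentials of $R_J$ is torsion-free. So $q$ is horizontal. This gives the last assertion over $R_J$, hence over $R$.
\end{proof}

\begin{Proposition}\label{prop:diagram}
There is a $\calG$-torsor $\wti\calA^{\rm loc}_\bK\to\calA^{\rm loc}_\bK$ with a smooth $\calG$-equivariant morphism $\wti\calA^{\rm loc}_\bK\to\Mloc$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:even}, the chain $H_1^{\rm dR}(A_\bullet)$ over $\calA^{\rm flat}_\bK$ carries a form satisfying (\ref{eq:integral}). So does the chain of Dieudonn\'e modules at any $\bar k$-point $x$. The latter has the same indices and discriminant as $\Lambda_\bullet$, by the conditions on degrees. By Lemma \ref{lem:normal} it is similar to the standard chain.

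Let $(R,\frm)$ be the completed strict local ring at $x$. By Proposition \ref{prop:smooth} b), the de Rham chain over $R$ is also standard. So the similitudes between $H_1^{\rm dR}(A_\bullet)$ and $\Lambda_\bullet$ form a $\calG$-torsor over $\calA^{\rm flat}_\bK$. The Hodge filtration maps this torsor to the closure $\rmM^{\rm flat}$ of $\Gr(s,n)_F$ in $\Mnv$.

Over $R/(\pi,\frm^2)$ the crystalline trivialization respects all the structures, again by Lemma \ref{lem:even}. So it gives a section of the torsor. Since $\calG$ is smooth, this section lifts to $R$. We obtain a homomorphism $R'\to R$, where $R'$ is a completed strict local ring of $\rmM^{\rm flat}$.

By Grothendieck--Messing theory, a first order deformation is determined by its Hodge filtration. Hence $R'\to R$ is surjective. Both rings are reduced and equidimensional of dimension $rs+1$. So $\Spec R$ is a union of irreducible components of $\Spec R'$. After normalization, the section therefore identifies each completed local ring of $\calA^{\rm loc}_\bK$ over $x$ with one of $\Mloc$. By equivariance, the pull-back of the torsor to $\calA^{\rm loc}_\bK$ is smooth over $\Mloc$ along the special fiber. On the generic fiber it is smooth by homogeneity.
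\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We form the linear modification in the sense of \cite[\S2]{P}:
\[
\wti\calA^{\rm reg}_\bK=\wti\calA^{\rm loc}_\bK\times_{\Mloc}\Mreg,\qquad\calA^{\rm reg}_\bK=\calG\backslash\wti\calA^{\rm reg}_\bK .
\]
The linearized ample bundle makes the descent effective. So $\calA^{\rm reg}_\bK$ is a scheme, projective over $\calA^{\rm loc}_\bK$. Property a) follows from Proposition \ref{prop:diagram} by base change. Properties b) and c) follow from a) and Theorem \ref{thm:local}, using the same construction over $O_L$ for the last assertion.
\end{proof}

\begin{Remark}\label{rem:parahoric}
Let $P^\circ\subset P$ be the parahoric subgroup, and let $T=G/G_{\rm der}$. Since $G_{\rm der}$ is simply connected, $P^\circ$ is the preimage in $P$ of the parahoric subgroup $T(\QQ_p)^\circ$. So $\Sh_{K^pP^\circ}$ is open and closed in $\Sh_\bK\times Z$, where $Z$ is a zero-dimensional Shimura variety for $T$ of level $T(\QQ_p)^\circ$ at $p$. The reflex norm maps units into $T(\QQ_p)^\circ$, so $Z$ is unramified above $p$. Hence the normalizations of our models in $\Sh_{K^pP^\circ}$ are finite \'etale over them. The same holds for CM fields.
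\end{Remark}

\section{General CM Fields}\label{s:CM}

We prove Theorem \ref{thm:CM}. As in \cite{YZZ1}, the splitting models of Pappas and Rapoport \cite{PR2} reduce a Weil restriction to a product. What we have to check is that this still works at wildly ramified unitary places.

Let $K_0\subset K$ be the totally real subfield. By Remark \ref{rem:parahoric} we may replace $K_p$ by the stabilizer of a rational point of the building. Such a point gives a lattice chain at each place of $K_0$ above $p$. Define $\calA^{\rm loc}_\bK$ over $O_L$ as in \S\ref{s:Shimura}, using all these chains. Here $L$ is a sufficiently large finite extension of $E_v$.

\subsection{The Local Model Diagram}
Let $\mathcal W$ be the ring of integers of a sufficiently large unramified extension of $\QQ_p$. Then $K_0\otimes\mathcal W$ is a product of totally ramified extensions $F_0$ of $\mathcal W[1/p]$. For each factor there are two possibilities for $F=K\otimes_{K_0}F_0$.
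\begin{itemize}
\item $F/F_0$ is ramified. Then the chain and its group $\calG$ are as in \S\ref{ss:parahoric}.
\item $F=F_0\times F_0$. Then the chain consists of two dual halves. We keep one half, a periodic chain in $F_0^n$, and let $\calG$ be its automorphism group.
\end{itemize}
Let $\rmM_{F_0}$ classify compatible stable subbundles of the $\Lambda_\rho\otimes_{\mathcal W}\calO_S$. In the ramified case we require them to be isotropic and of half rank. Put $H=\prod\Res_{O_{F_0}/\mathcal W}\calG$. Let $\Mloc$ be the normalized closure, in $\prod\rmM_{F_0}\otimes O_L$, of the component of the generic fiber given by the signature.

The proof of Proposition \ref{prop:diagram}, applied to each factor, gives a smooth morphism $\calA^{\rm loc}_\bK\to[\Mloc/H]$. The only change is that Lemma \ref{lem:even} is applied to all forms $\Tr_{K_0/\QQ}(\xi q)$, $\xi\in K_0$, which are integral on a given lattice. By trace duality their integrality amounts to the quadratic conditions in (\ref{eq:integral}). In view of Proposition \ref{prop:KKMS}, it remains to find an $H$-equivariant log smooth modification of $\Mloc$.

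\subsection{Splitting Models}
Consider a ramified factor. Let $\tau_1,\dots,\tau_l\in O_L$ be the conjugates of $\pi_0$ over $\mathcal W$. Choose $C\in\mathcal W[\tau]$, non-zero modulo $p$, with $\pi_0C(\pi_0)=\pi+\bar\pi$. Let $\calL^0_\bullet$ be the standard chain over $R=O_L[\tau]$ with $\theta=\tau C(\tau)$. Its reduction modulo $\prod_i(\tau-\tau_i)$ is $\Lambda_\bullet\otimes_{\mathcal W}O_L$. Let $(\rmM_i,\calG_i)$ be the fiber of $(\rmM_R,\calG_R)$ at $\tau=\tau_i$. It is a base change of $(\Mnv,\calG_O)$.

Let $\rmM^{\rm spl}$ classify the sequences of periodic chains
\[
\calL^0_\bullet\otimes\calO_S\supset\calL^1_\bullet\supset\dots\supset\calL^l_\bullet
\]
with two properties. Each $\calL^{i-1}_\rho/\calL^i_\rho$ is locally free of rank $n$ over $\calO_S$ and killed by $\tau-\tau_i$. The form $q^i=q/\prod_{j\le i}(\tau-\tau_j)$ satisfies (\ref{eq:integral}) on $\calL^i_\bullet$. The last chain defines an $H$-equivariant modification $\rmM^{\rm spl}\to\rmM_{F_0}\otimes O_L$.

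Consider the projective scheme of sequences truncated at $\calL^{i-1}_\bullet$. At a $\bar k$-point, Lemma \ref{lem:normal} applies to $(\calL^{i-1}_\bullet,q^{i-1})$ over $\bar k[[\tau]]$. Indeed the indices and the discriminant are the standard ones, and $u\ne\bar u$ by the choice of $C$. Now apply Proposition \ref{prop:smooth} b) over the $(\tau-\tau_i)$-adic completion of $\calO_S[\tau]$, with $S$ strictly local. It shows that the fiber of $(\calL^{i-1}_\bullet,q^{i-1})$ at $\tau=\tau_i$ defines a $\calG_i$-torsor. The choices of $\calL^i_\bullet$ form the twist of $\rmM_i$ by this torsor. By induction we obtain a smooth $H$-invariant morphism
\begin{equation}\label{eq:spl}
\rmM^{\rm spl}\longrightarrow\prod_i[\rmM_i/\calG_i].
\end{equation}

For a split factor, the same construction without forms is that of \cite{PR2}. It gives (\ref{eq:spl}) with $\rmM_i$ a base change of the usual local model for $\mathrm{GL}_n$ over $O_{F_0}$. This local model also has a toric presentation. To see this, apply Theorem \ref{thm:broken} over $O_{F_0}$, with $\gamma$ a uniformizer, to the chain $\bigoplus_ja^{\lceil\rho-d_j\rceil}\calO(B)e_j$. Here $N$ is a common denominator of the $d_j$, and $\deg e_j=Nd_j$. The hypotheses are checked as in Proposition \ref{prop:first}, omitting the step which concerns $q$. The fiber $M^-$ is a Grassmannian.

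\subsection{Proof of Theorem \ref{thm:CM}}
By Proposition \ref{prop:torify}, each $\rmM_i$ has an equivariant modification which is a base change of a log smooth scheme. Pull these back along (\ref{eq:spl}). Take the product over all factors $F_0$, normalize, and keep the component given by the signature.

Smooth locally, the result is a fiber product of log smooth schemes in the category of fine saturated log schemes. So it is log smooth over $O_L$. It is also an $H$-equivariant modification of $\Mloc$. By Proposition \ref{prop:KKMS}, it has an equivariant semi-stable modification after enlarging $L$. The corresponding linear modification of $\calA^{\rm loc}_\bK$ is semi-stable.\qed

\begin{thebibliography}{AKMW}

\bibitem[AdJ]{AdJ} D. Abramovich and A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. 6 (1997).

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

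\bibitem[AT]{AT} D. Abramovich and M. Temkin, \emph{Luna's fundamental lemma for diagonalizable groups}, Algebr. Geom. 5 (2018).

\bibitem[An]{An} J. Ansch\"utz, \emph{Extending torsors on the punctured $\mathrm{Spec}(A_{\rm inf})$}, arXiv:1804.06356.

\bibitem[BZZ]{BZZ} S. Bijakowski, I. Zachos and Z. Zhao, \emph{On the geometry of splitting models}, arXiv:2501.05950.

\bibitem[BT]{BT} F. Bruhat and J. Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local. II. Groupes unitaires}, Bull. Soc. Math. France 115 (1987).

\bibitem[Dr]{Dr} V. Drinfeld, \emph{On algebraic spaces with an action of $\mathbb G_m$}, arXiv:1308.2604.

\bibitem[FHLR]{FHLR} N. Fakhruddin, T. Haines, J. Louren\c{c}o and T. Richarz, \emph{Singularities of local models}, arXiv:2208.12072.

\bibitem[Ge]{Ge} A. Genestier, \emph{Un mod\`ele semi-stable de la vari\'et\'e de Siegel de genre 3 avec structures de niveau de type $\Gamma_0(p)$}, Compositio Math. 123 (2000).

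\bibitem[HLS]{HLS} Q. He, Y. Luo and Y. Shi, \emph{Regular models of ramified unitary Shimura varieties at maximal parahoric level}, arXiv:2410.04500.

\bibitem[IT]{IT} L. Illusie and M. Temkin, \emph{Expos\'e VIII. Gabber's modification theorem (absolute case)}, Ast\'erisque 363--364 (2014).

\bibitem[Ka]{Ka} K. Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KM]{KM} W. Kim and K. Madapusi Pera, \emph{2-adic integral canonical models}, Forum Math. Sigma 4 (2016). Numbering as in arXiv:1512.02540.

\bibitem[Kr]{Kr} N. Kr\"amer, \emph{Local models for ramified unitary groups}, Abh. Math. Sem. Univ. Hamburg 73 (2003).

\bibitem[MP]{MP} R. MacPherson and C. Procesi, \emph{Making conical compactifications wonderful}, Selecta Math. 4 (1998).

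\bibitem[Ni]{Ni} W. Nizio{\l}, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006).

\bibitem[P]{P} G. Pappas, \emph{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. 9 (2000).

\bibitem[PR2]{PR2} G. Pappas and M. Rapoport, \emph{Local models in the ramified case. II. Splitting models}, Duke Math. J. 127 (2005).

\bibitem[PR3]{PR3} G. Pappas and M. Rapoport, \emph{Local models in the ramified case. III. Unitary groups}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[PZ]{PZ} G. Pappas and X. Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton, 1996.

\bibitem[W]{W} J. W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.

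\bibitem[Y]{Y} J. Yang, \emph{Wildly ramified unitary local models for special parahorics. The odd dimensional case}, arXiv:2406.16774.

\bibitem[YZZ1]{YZZ1} J. Yang, I. Zachos and Z. Zhao, \emph{On semi-stable integral models for Shimura varieties}, arXiv:2608.07105.

\bibitem[YZZ2]{YZZ2} J. Yang, I. Zachos and Z. Zhao, \emph{Regular integral models of Shimura varieties and a conjecture of Pappas}, arXiv:2610.09475.

\bibitem[Z]{Z} I. Zachos, \emph{Semi-stable models for some unitary Shimura varieties over ramified primes}, arXiv:2210.14043.

\bibitem[ZZ1]{ZZ1} I. Zachos and Z. Zhao, \emph{Semi-stable and splitting models for unitary Shimura varieties over ramified places. I}, arXiv:2309.16463.

\bibitem[ZZ2]{ZZ2} I. Zachos and Z. Zhao, \emph{Semi-stable and splitting models for unitary Shimura varieties over ramified places. II}, arXiv:2405.06163.

\end{thebibliography}

\end{document}
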